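\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}
\def\C{\mathcal C}\def\W{\mathcal W}\def\U{\mathcal U}
\def\cE{\mathcal E}\def\cS{\mathcal S}\def\cG{\mathcal G}
\def\eps{\varepsilon}\def\les{\lesssim}\def\ges{\gtrsim}\def\1{\mathbf 1}
\DeclareMathOperator{\Lip}{Lip}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\rad}{rad}

\begin{document}
\title{Sharp asymptotics for random Euclidean assignment\\ with a small excess of supply}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
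We assign $n$ uniform random points to $(1+\eps)n$ uniform random points on a flat torus at minimal quadratic cost, and find the sharp asymptotics of the cost per point as $n\to\infty$ and then $\eps\to0$, in every dimension $d\ge2$. For $d=2$ the cost diverges logarithmically. The gain over the balanced problem is asymptotically a constant times $\eps^{2/3}$ for $d=3$, times $\eps\log\frac1\eps$ for $d=4$, and times $\eps(\log\frac1\eps)^{2/d}$ for $d\ge5$. We compare the dual variables, in the uniform norm, with the solution of an obstacle problem for the Laplacian. The comparison rests on an exact identity, which holds because the Jacobian matrix of the dual variables with respect to the points is triangular.
\end{abstract}

\section{Introduction}

For $d\ge2$, let $\T$ be the flat torus of side $L$ and integer volume $n=L^d$, let $X=\{X_1,\dots,X_n\}$ and $Y=\{Y_1,\dots,Y_{n+k}\}$ consist of independent uniform points of $\T$, and let
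\begin{equation}\label{problem}
\C(X,Y):=\min_{\pi\ \mathrm{injective}}\ \sum_{i}\tfrac12|X_i-Y_{\pi(i)}|^2 .
\end{equation}
We think of $X$ as demand and of $Y$ as supply. Write $c_n(\eps):=\frac1n\E\,\C(X,Y)$ for $k=\lceil\eps n\rceil$. Our main result quantifies the effect of a small excess of supply.

\begin{theorem}\label{th:cost}
The limit $c(\eps):=\lim_{n\to\infty}c_n(\eps)$ exists for all small $\eps>0$, and also for $\eps=0$ if $d\ge3$. There are $\gamma>0$ and $b\in\R$ such that, as $\eps\to0$,
\begin{align*}
c(\eps)&=\tfrac1{2\pi}\log\tfrac1\eps+b+O(\eps^\gamma)&&\text{if }d=2,\\
c(0)-c(\eps)&=\big(\tfrac32A_3+O(\eps^\gamma)\big)\,\eps^{2/3}&&\text{if }d=3,\\
c(0)-c(\eps)&=\big(\tfrac1{2\pi}+o(1)\big)\,\eps\log\tfrac1\eps&&\text{if }d=4,\\
c(0)-c(\eps)&=\big(\kappa_d+o(1)\big)\,\eps\,(\log\tfrac1\eps)^{2/d}&&\text{if }d\ge5.
\end{align*}
Moreover, $c_n(\eps)=c(\eps)+O(\eps^2)$ uniformly in $L\ge\eps^{-16}$.
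\end{theorem}

The constants $A_3$ and $\kappa_d$ are positive and finite. To define the first, let $d\le3$, let $\Xi$ be white noise on $\R^d$, and let $W$ be the minimal solution of
\[
W\ge0,\qquad-\Delta W\ge\sqrt2\,\Xi-1\quad\text{in }\R^d,
\]
constructed in Lemma \ref{lem:W}. Then $A_d:=\E W(0)$. To define the second, set
\[
\Ent(\alpha,\beta):=\int_{\R^d}(\alpha\log\alpha-\alpha+1)+(\beta\log\beta-\beta+1)
\]
for two densities $\alpha,\beta$, and let $\tau_{\alpha,\beta}(r):=\max\{R:\alpha(B_R)\le\beta(B_r)\}$. Then
\begin{equation}\label{kappa}
\kappa_d:=\sup\Big\{\int_0^\infty(\tau_{\alpha,\beta}(r)-r)\,dr\ :\ \alpha\le1\le\beta\text{ radial},\ \Ent(\alpha,\beta)\le1\Big\}.
\end{equation}

We obtain Theorem \ref{th:cost} by summing over $k$ the value of one more point of supply,
\begin{equation}\label{price}
v(y):=\C(X,Y)-\C(X,Y\cup\{y\}),
\end{equation}
which we call the price at $y$.

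\begin{theorem}\label{th:price}
Let $\eps=k/n\to0$ with $\eps^{-15}\le L\le\eps^{-17}$.
\begin{itemize}
\item[(i)] If $d\in\{2,3\}$, one can couple $(X,Y)$ with $\Xi$ so that for some $\gamma>0$ and every $x\in\R^d$,
\[
\E\big|\eps^{\frac4d-1}v(\eps^{-\frac2d}x)-W(x)\big|=O(\eps^\gamma).
\]
\item[(ii)] If $d=4$, then $\E v(0)=(\frac1{2\pi}+o(1))\log\frac1\eps$.
\item[(iii)] If $d\ge5$, then $\E v(0)=(\kappa_d+o(1))(\log\frac1\eps)^{2/d}$.
\end{itemize}
\end{theorem}

For $k=0$, the logarithmic divergence in the plane was discovered by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. Its constant was predicted by Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS}, who replaced the Monge--Amp\`ere equation by the Poisson equation, and was established by Ambrosio, Stra and Trevisan \cite{AST}. For $d\ge3$ the cost per point converges on the cube \cite{GT}. The recent refinements \cite{AGGT,FM,HW,Xu} also concern equal masses or intensities.

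Much less is known about the dependence on $k$. For independent exponential costs it is given by the Coppersmith--Sorkin formula, proved in \cite{LW,NPS}. In the Euclidean setting, a fixed positive imbalance removes the planar logarithm; see Huesmann and Sturm \cite{HS} and del Barrio and Matr\'an \cite{dBM}. For the distance cost, Kanoria \cite{Ka} found the order of magnitude in every dimension, except in the planar range $n^{1-\delta}<k<\delta n$; for $d\ge3$ these bounds do not depend on $k$. Estimating the expected cost for unequal sample sizes is stated as an open question in \cite{SZO}, where approximate formulas are proposed. Theorem \ref{th:cost} answers it near balance for the quadratic cost on the torus. We know of no earlier determination of even the order of $c(0)-c(\eps)$.

The mechanism is the following. The price is nonnegative and vanishes at unmatched supply, so the ansatz of \cite{CLPS} leads to an obstacle problem. The excess $\eps\ell^d$ in a box of side $\ell$ equals the fluctuation $\ell^{d/2}$ when $\ell=\eps^{-2/d}$, and $v$ should have the size of the Newtonian potential of the noise on this scale. The same heuristic is used for nonlinear screening in compensated semiconductors \cite{SE}. The potential grows like a power of $\ell$ for $d\le3$. It is logarithmically correlated for $d=4$, where the picture resembles entropic repulsion for the planar free field \cite{BDG}. For $d\ge5$ the price is set by rare wells, in which the equation remains nonlinear.

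The main difficulty is that both measures are atomic. The displacement samples the gradient of the potential only at the very points that determine the potential, and this sampling could be biased. We rule out a bias by moving each $X_i$ in proportion to its own dual variable. Optimal alternating paths form a forest, so this transformation has a triangular Jacobian matrix, and its degree yields an exact identity (Proposition \ref{prop:jacobian}). Triangular Jacobians play a similar role in Girsanov-type theorems \cite{UZ}. The identity gives a Poisson equation for the dual variables, with a remainder that is quadratic in the displacement. In Proposition \ref{prop:linear} we control this remainder by comparing with the linear equation on large scales and by using invariance under unimodular linear maps. Both techniques belong to the variational regularity theory for optimal transport \cite{GO,GHO}; here the first takes the form of a compactness argument.

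Section \ref{sec:not} fixes the notation. Section \ref{sec:prelim} contains the auxiliary results on obstacle problems, on the noise and on convex functions. In Section \ref{sec:main} we prove the identity and the linearization, then Theorem \ref{th:price}, and finally Theorem \ref{th:cost}.

\section{Notation}\label{sec:not}

We write $a\les b$ for $a\le Cb$ with $C=C(d)$, and $a\sim b$ when $a\les b\les a$. Throughout, $L$ is large, $k\ge1$, and $\eps=k/n$ is small. An estimate holds \emph{with overwhelming probability} (w.o.p.) if for every $p$ it fails with probability at most $L^{-p}$, where constants and smallness conditions may depend on $p$. Only one large value $p=p(d)$ is needed in the end. Polynomially many such estimates hold simultaneously. By passing to a fine grid, they are also uniform in any parameter on which they depend with a polynomial Lipschitz constant. Exceptional events are negligible in expectations of polynomially bounded variables.

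Point sets are identified with counting measures, densities with the corresponding measures, and objects on $\T$ with their periodic extensions. The noise is
\[
\xi:=X-Y+\eps .
\]
Fix a smooth radial probability density $\rho$, supported in $B_1$ and positive on $\overline B_{1/2}$. We put $\rho_r:=r^{-d}\rho(\cdot/r)$ and $f_r:=f*\rho_r$. Let $G$ be the fundamental solution of $-\Delta$ on $\R^d$. By Newton's theorem, $G_r-G_R$ vanishes outside $B_R$ for $r\le R$.

The \emph{dyadic} scales are the numbers $2^{-j}L$ with $j\ge3$. For dyadic $R<L/8$ let $\zeta^R:=G_R-G_{2R}$, and let $\zeta^{L/8}$ be the periodic mean-zero solution of $-\Delta\zeta=\rho_{L/8}-\frac1n$. Then $|\nabla^j\zeta^R|\les R^{2-d-j}$ for $0\le j\le3$, and the support of $\zeta^R$ in $\T$ has diameter $\les R$. For dyadic $r$ we set
\[
\Phi^r:=\sum_{R\ge r\ \mathrm{dyadic}}\zeta^R,\qquad h^r:=\Phi^r*\xi,\qquad\text{so that}\quad-\Delta\Phi^r=\rho_r-\tfrac1n,\quad-\Delta h^r=\xi_r .
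\]
Finally, $\Lambda:=(\log L)^{1/d}$ if $d\ge3$, $\Lambda:=(\log L)^{3/2}$ if $d=2$, and
\[
H_*:=\begin{cases}\eps^{-1}(\log L)^3&d=2,\\ \eps^{-1/3}\log L&d=3,\\ \log L&d=4,\\ (\log L)^{2/d}&d\ge5.\end{cases}
\]
Note that $H_*\ge\Lambda^2$.

\section{Preliminaries}\label{sec:prelim}

Let $D$ be the torus or a closed ball, and let $f$ be the Laplacian of a continuous function minus a positive constant. We call $w\in C(D)$ \emph{admissible} for $f$ if $w\ge0$ and $-\Delta w\ge f$ in the interior of $D$. We denote by $\W_D[f]$ the pointwise infimum of the admissible functions.

\begin{lemma}\label{lem:obstacle}
\begin{itemize}
\item[(i)] $\W_D[f]$ increases with $f$ and with $D$. For continuous $g$,
\[
|\W_D[f-\Delta g]-\W_D[f]|\le\osc_Dg.
\]
\item[(ii)] If $w$ is admissible on $\T$ and $-\Delta w=f$ outside a nonempty closed set $F$, then $0\le w-\W_\T[f]\le\max_Fw$.
\item[(iii)] If $\overline B_R\subset D$ and some admissible $w$ satisfies $w<\frac{\delta}{2d}R^2$ on $D$, then
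\[
\W_D[f]\le\W_{B_R}[f+\delta]+\tfrac{\delta}{2d}|x|^2\quad\text{in }B_R.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Monotonicity is clear. If $w$ is admissible for $f$, then $w+g-\min g$ is admissible for $f-\Delta g$, which gives (i). For (ii), let $\tilde w$ be admissible. Then $w-\tilde w$ is subharmonic outside $F$, so it attains its maximum on $F$. For (iii), let $\tilde w$ be admissible for $f+\delta$ on $B_R$. The function $\min\{w,\tilde w+\frac\delta{2d}|x|^2\}$ equals $w$ near $\partial B_R$. Extended by $w$, it is admissible for $f$ on $D$.
\end{proof}

For $d\le3$, white noise is locally the Laplacian of a continuous function, and its obstacle problem on bounded domains was studied in \cite{NT}. We need the problem on the whole space.

\begin{lemma}\label{lem:W}
Let $d\in\{2,3\}$. For $b>0$ put $W_{b,R}:=\W_{B_R}[\sqrt2\,\Xi-b]$, $W_{b,\infty}:=\sup_RW_{b,R}$ and $W:=W_{1,\infty}$. Then $A_d=\E W(0)\in(0,\infty)$, and for large $R$,
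\[
\E W_{b,\infty}(x)=b^{1-\frac4d}A_d,\qquad\E(W-W_{1,R})(x)\les\frac1R\quad\text{if }|x|\le\frac R2 .
\]
\end{lemma}

\begin{proof}
Let $a(R):=\E W_{1,R}(0)$. By Lemma \ref{lem:obstacle}(i), $a$ is increasing, $W_{b,\infty}$ is stationary, and $W_{1,R}\le\osc_{B_R}\sqrt2\,G*(\1_{B_R}\Xi)$ has second moment $\les R^C$. By scaling, $W_{b,R}(0)$ has the law of $b^{1-4/d}W_{1,b^{2/d}R}(0)$.

Let $r=\log R$ and $g=\sqrt2\,(G-G_r)*\Xi$. By standard bounds for Gaussian suprema, $\sqrt2\,\Xi_r\le1$ and $|g|\le r^2$ on $B_{R^2}$, except with probability smaller than any power of $1/R$. In that case $g-\min g$ is admissible on $B_{R^2}$. Lemma \ref{lem:obstacle}(iii) with $\delta=1/R$ then gives $W_{1,R^2}(0)\le W_{1-1/R,R}(0)$. Therefore
\[
a(R^2)\le(1+C/R)\,a(R)+C/R .
\]
Iterating, we find that $a$ is bounded and that $A_d-a(R)\les1/R$. The estimate at $x$ follows from $B_{R/2}(x)\subset B_R$. Finally, Green's formula bounds $W_{1,1}(0)$ from below by the positive part of a nondegenerate Gaussian variable, so $A_d>0$.
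\end{proof}

We next collect estimates on the noise.

\begin{lemma}\label{lem:noise}
If $|f|+|\nabla f|\le L^C$ on $\T$, then w.o.p.
\begin{equation}\label{bernstein}
\sup|f*(X-1)|+\sup|f*(Y-1-\eps)|\les\|f\|_2\sqrt{\log L}+\|f\|_\infty\log L .
\end{equation}
Moreover, w.o.p., for all dyadic $\Lambda\le r<R$,
\begin{gather}
|X_r-1|+|Y_r-1-\eps|\les r^{-\frac d2}\sqrt{\log L}\le(\Lambda/r)^{\frac d2},\qquad|\nabla h^r|\les\Lambda,\label{counts}\\
|h^r-h^R|\les\begin{cases}R^{2-\frac d2}\sqrt{\log L}&d\le3,\\ \sqrt{\log(R/r)\log L}&d=4,\\ \Lambda^2(\Lambda/r)^{1/2}&d\ge5,\end{cases}\label{potential}
\end{gather}
$h^r$ itself obeys \eqref{potential} with $R=L$, and some function $w\les H_*$ is admissible for $\xi_r-\eps$ on $\T$.
\end{lemma}

\begin{proof}
Estimate \eqref{bernstein} is Bernstein's inequality. Applied to $\rho_r$, $\nabla\Phi^r$, $\Phi^r-\Phi^R$ and $\Phi^r$, it gives \eqref{counts} and \eqref{potential}. For the last claim let $R_0=C(\eps^{-2}\log L)^{1/d}$ with $C$ large. If $R_0>L/8$, take $w=h^r-\min h^r$. Otherwise let $R$ be the least dyadic scale with $R\ge\max\{r,R_0\}$. Then $\xi_R\le\eps$ by \eqref{counts}, and we take $w=h^r-h^R-\min(h^r-h^R)$.
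\end{proof}

By \eqref{counts}, every ball of radius $r\ge\Lambda$ contains $\les r^d$ points.

\begin{lemma}\label{lem:coupling}
Let $L\ge\eps^{-15}$. Let $Q$ be a cube of side at most $\eps^{-2}$, divided into cubes of side $s\in[1,\eps^{-2/d}]$. There are a coupling of $(X,Y)$ with a white noise $\Xi$ and an event of probability $\les\eps^{13d}$ with the following property. Outside this event, for each $f\in C^1(Q)$, w.o.p.
\[
\Big|\int_Qf\,d\xi-\sqrt2\int_Qf\,d\Xi\Big|\les\big(s\|\nabla f\|_2+s^{-\frac d2}\|f\|_2\big)\sqrt{\log L}+\|f\|_\infty\log L .
\]
\end{lemma}

\begin{proof}
In $Q$, the pair $(X,Y)$ is within total variation distance $2|Q|/n$ of two independent Poisson processes, so we may replace it by these. A Poisson variable $N$ of mean $m\ge1$ can be coupled with a standard Gaussian $Z$ so that $|N-m-\sqrt mZ|$ has an exponential moment bounded uniformly in $m$ \cite{KMT}. Since $\eps s^{d/2}\le1$, we can therefore construct $\Xi$ so that the differences $\xi(Q')-\sqrt2\,\Xi(Q')$, over the small cubes $Q'$, are independent and centered, with bounded exponential moments.

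Let $\bar f$ be equal to the average of $f$ on each $Q'$. Bernstein's inequality for these differences bounds the contribution of $\bar f$. For $f-\bar f$, estimate the Poisson and the Gaussian integral separately and use $\|f-\bar f\|_2\les s\|\nabla f\|_2$.
\end{proof}

In dimension four we need to know how high the potential of white noise gets along a Brownian path.

\begin{lemma}\label{lem:thick}
Let $d=4$ and $\Gamma^a:=2\sqrt2\,\pi\,(G_a-G_1)*\Xi$, and let $\mathsf B$ be an independent Brownian motion. For every $q<2$,
\[
\lim_{a\to0}\P\Big(\max_{0\le z\le1}\Gamma^a(\mathsf B_z)\ge q\log\tfrac1a\Big)=1.
\]
\end{lemma}

\begin{proof}
We use the following theorem \cite[Th.~1.1]{Be}. Let $\Gamma$ be a centered Gaussian field on a bounded domain whose covariance is $-\log|x-y|$ plus a continuous function, and let $\nu$ be a finite measure with $\iint|x-y|^{-p}d\nu\,d\nu<\infty$ for all $p<2$. Then for $0<q''<2$, the variable $\int\exp(q''\Gamma_a-\frac12q''^2\E\Gamma_a^2)\,d\nu$ converges in $L^1$ as $a\to0$.

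We condition on $\mathsf B$, let $\nu$ be its occupation measure on $[0,1]$, and take $\Gamma=2\sqrt2\,\pi(G-G_1)*\Xi$. The hypotheses hold almost surely, and $\Gamma_a-\Gamma^a\to0$ locally uniformly. Let $q<q'<q''<2$. The integral has mean one and is uniformly integrable, so it exceeds $\frac12$ with probability bounded below. The part of it coming from $\{\Gamma_a\le q'\log\frac1a\}$ has mean tending to zero, because $\E\Gamma_a^2=\log\frac1a+O(1)$ and $q'<q''$. Hence the maximum of $\Gamma_a$ along the path exceeds $q'\log\frac1a$ with probability bounded below. By Gaussian concentration its fluctuations are $O(\sqrt{\log(1/a)})$, and the claim follows.
\end{proof}

The last two lemmas concern Lipschitz functions $V$ on $\R^d$ for which $\psi:=V+\frac12|\cdot|^2$ is convex. The Legendre transform of $\psi$ is
\begin{equation}\label{defU}
\psi^*=\tfrac12|\cdot|^2-U,\qquad U(x):=\min_y\big(V(y)+\tfrac12|x-y|^2\big).
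\end{equation}

\begin{lemma}\label{lem:liouville}
Let $0\le\eta\le1$ and $\nabla\psi\sharp(1-\eta)=1$, and assume that every point of $\spt\eta$ minimizes $V$. Then $V$ is affine.
\end{lemma}

\begin{proof}
For Borel sets $F$ we have $|\partial\psi^*(F)|=|(\nabla\psi)^{-1}(F)|\ge|F|$, with equality if $\eta=0$. If $\eta=0$, we apply the J\"orgens--Calabi--Pogorelov theorem: an entire convex function whose Monge--Amp\`ere measure is Lebesgue measure is a quadratic polynomial \cite{CL,Fi}. Thus $\psi^*$ and $\psi$ are quadratic, and $V$, being Lipschitz, is affine.

Let now $\eta\ne0$. The absolutely continuous part of the Monge--Amp\`ere measure has the pointwise Hessian determinant as its density \cite{Mc}, so $\det\nabla^2\psi^*\ge1$ a.e. By the arithmetic-geometric mean inequality, $\Delta\psi^*\ge d$ in the sense of distributions. Hence $U$ is superharmonic. It attains its minimum wherever $V$ does, so $U$ is constant, and so is $V$.
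\end{proof}

For pairs competing in \eqref{kappa}, the entropy bound gives $\int_{B_r}|\alpha-1|+|\beta-1|\les1+r^{d/2}$. Therefore $\tau_{\alpha,\beta}(r)-r\les(1+r)^{1-d/2}$, and $0<\kappa_d<\infty$ for $d\ge5$. A symmetrization in the manner of Talenti \cite{Ta} shows that radial wells are the deepest.

\begin{lemma}\label{lem:symm}
Let $d\ge5$ and $V\ge V(0)=0$. Assume that $\nabla\psi\sharp(\beta-\eta)=\alpha$ with $0\le\eta\le\beta$ and $\Ent(\alpha,\beta)\le1$. Then the average of $U$ over any sphere centered at $0$ is at most $\kappa_d$.
\end{lemma}

\begin{proof}
Let $1-\bar\alpha$ and $\bar\beta-1$ be the symmetric decreasing rearrangements of $(1-\alpha)_+$ and $(\beta-1)_+$. The pair $(\bar\alpha,\bar\beta)$ competes in \eqref{kappa}; put $\tau=\tau_{\bar\alpha,\bar\beta}$. Write $\rad F$ for the radius of a ball of volume $|F|$, and $K_z:=\{\psi\le z\}$ for $z>0$. As $\psi^*$ is differentiable $\alpha$-a.e., we have $\alpha(\partial\psi(K_z))\le\beta(K_z)$. Hence
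\begin{equation}\label{radii}
\rad\partial\psi(K_z)\le\tau(\rad K_z).
\end{equation}

Let $m(z,e):=\max_{y\in K_z}y\cdot e$ for $|e|=1$, and let $m(z):=\langle m(z,\cdot)\rangle$, where brackets denote the spherical average. Both are concave in $z$, and $m$ increases from $0$ to $\infty$. Urysohn's inequality states that $\rad K_z\le m(z)$.

At a point $y$ realizing $m(z,e)$ there is a subgradient $se\in\partial\psi(y)$ with $s=s(z,e)>0$. The subgradient inequality gives $m(z',e)\le m(z,e)+(z'-z)/s$ for all $z'>0$, so $\partial_zm(z,e)=1/s$ a.e. If $0\le s'<s$ and $s'e\in\partial\psi(y')$, then $y'\cdot e\le y\cdot e$ by monotonicity, and therefore $\psi(y')\le\psi(y)$. Thus $\partial\psi(K_z)$ contains the segment $[0,se]$. For a.e.\ $z$ this yields
\[
\rad\partial\psi(K_z)\ge\langle s^d\rangle^{1/d}\ge\langle s^{-1}\rangle^{-1}=1/m'(z).
\]
Together with \eqref{radii} we get $1\le\tau(m)m'$, and so $z\le\int_0^{m(z)}\tau\le\frac12m(z)^2+\kappa_d$. Given $R$, choose $z$ with $m(z)=R$. Averaging $\psi^*(Re)\ge R\,m(z,e)-z$ over $e$ gives $\langle\psi^*(R\,\cdot)\rangle\ge\frac12R^2-\kappa_d$, which is the claim by \eqref{defU}.
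\end{proof}

\section{Proofs of the main results}\label{sec:main}

Let $\pi$ be the minimizer in \eqref{problem}, which is almost surely unique. Let $D_i$ be a shortest vector from $X_i$ to $Y_{\pi(i)}$, let $\eta$ be the set of unmatched points of $Y$, and put
\[
u_i:=\C(X,Y)-\C(X\setminus\{X_i\},Y).
\]
It is classical that these marginal costs solve the dual problem \cite{Le}. We include the proof because we need the forest it produces.

\begin{lemma}\label{lem:dual}
We have $v=0$ on $\eta$, and
\begin{equation}\label{dual}
v(y)=\max\Big\{0,\max_i\big(u_i-\tfrac12|y-X_i|^2\big)\Big\},\qquad u_i=v(Y_{\pi(i)})+\tfrac12|D_i|^2 .
\end{equation}
Moreover, there is a rooted forest on $\{1,\dots,n\}$ such that $u_i=\frac12|X_i-Y_{\pi(i)}|^2$ if $i$ is a root, while if $i$ has parent $j$,
\begin{equation}\label{forest}
u_i=\tfrac12|X_i-Y_{\pi(i)}|^2-\tfrac12|X_j-Y_{\pi(i)}|^2+u_j .
\end{equation}
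\end{lemma}

\begin{proof}
The first formula in \eqref{dual} follows by distinguishing which $X_i$, if any, is assigned to the new point $y$.

A chain $i=i_0,i_1,\dots,i_l$ encodes the following move: delete $X_i$, and reassign $X_{i_j}$ to $Y_{\pi(i_{j-1})}$ for $1\le j\le l$. Its gain is
\[
\sum_{j=0}^l\tfrac12|X_{i_j}-Y_{\pi(i_j)}|^2-\sum_{j=1}^l\tfrac12|X_{i_j}-Y_{\pi(i_{j-1})}|^2 .
\]
The symmetric difference of $\pi$ and an optimal assignment of $X\setminus\{X_i\}$ consists of one such chain with distinct indices, and of other alternating paths and cycles. The latter gain nothing, since $\pi$ is optimal. So $u_i$ is the maximal gain of a chain starting at $i$. We may allow repeated indices, because cycles gain nothing.

Maximizing over $i_1$ last gives the second formula in \eqref{dual}. If $y\in\eta$, we can perform a maximizing move and then assign $X_i$ to $y$. Hence $u_i\le\frac12|X_i-y|^2$ and $v(y)=0$.

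For the forest, choose for each $i$ a maximizing chain of least length, and let $i_1$ be the parent of $i$ if $l\ge1$. The tail of a maximizing chain is maximizing. This gives \eqref{forest}, and shows that the least length decreases strictly from child to parent.
\end{proof}

By \eqref{dual}, $v+\frac12|\cdot|^2$ is convex on $\R^d$ and has the subgradient $X_i$ at $X_i+D_i$. It follows that
\begin{equation}\label{basic}
|D_i|\le\Lip v\le(2\sup v)^{1/2},\qquad u_i=\min_y\big(v(y)+\tfrac12|y-X_i|^2\big).
\end{equation}
Also $0\le v\le\max_iu_i\le dL^2$. We will use Shapley's theorem on complements and substitutes \cite{Sh}: as long as $|X|\le|Y|$, the price $v$ does not increase when points are removed from $X$ or added to $Y$.

By a \emph{blow-up} of a sequence of configurations, at points $y_0$ and scales $r\ges\Lip v$, we mean the rescaling $y\mapsto(y-y_0)/r$, where each point gets mass $r^{-d}$ and $v$ becomes $r^{-2}v(y_0+r\,\cdot)$. If $v(y_0)/r^2$ is unbounded, we subtract it. Suppose that the rescaled $X$ and $Y$ converge vaguely to densities $\alpha$ and $\beta$. Along a subsequence, the rescaled $v$ converges locally uniformly to some $V$, and the rescaled $\eta$ converges to some $\bar\eta\le\beta$. Then
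\begin{equation}\label{blowup}
\nabla\psi\sharp(\beta-\bar\eta)=\alpha\quad\text{for }\psi=V+\tfrac12|\cdot|^2,\qquad\text{and $V$ is minimal on }\spt\bar\eta .
\end{equation}
Indeed, the rescaled displacements are bounded, so the matchings converge to a coupling of $\beta-\bar\eta$ and $\alpha$, and this coupling is supported in the graph of $\partial\psi$.

The following identity links the displacements to the dual variables.

\begin{proposition}\label{prop:jacobian}
Let $f$ be smooth on $\T$, let $e$ be a unit vector and let $H>0$. Set
\[
a_i:=(u_i\wedge H)\,\partial_ef(X_i)-\1_{\{u_i<H\}}\,f(X_i)\,e\cdot D_i .
\]
Then $\E\prod_{i=1}^n(1+a_i)=1$.
\end{proposition}

\begin{proof}
Fix $Y$. Each $u_i$ is a Lipschitz function of $(X_1,\dots,X_n)\in\T^n$. Consider the periodic Lipschitz vector field $F$ with components $F_i=f(X_i)(u_i\wedge H)\,e$. As the determinant is a null Lagrangian, $\det(I+\nabla F)$ has average one over $\T^n$.

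Split $\T^n$ into finitely many measurable sets on which $\pi$ and the forest are constant. On each of them, \eqref{forest} expresses $u_i$ as a Lipschitz function of $X_i$ and of the points indexed by the ancestors of $i$. Two Lipschitz functions have the same gradient a.e.\ on the set where they agree. Hence, almost everywhere, $\nabla_{X_i}u_i=-D_i$, and $\nabla_{X_j}u_i=0$ unless $j=i$ or $j$ is an ancestor of $i$. If we list ancestors first, $I+\nabla F$ is block triangular. Its $i$-th diagonal block is a rank-one perturbation of the identity with determinant $1+a_i$.
\end{proof}

We now derive an equation for the measure $\U:=\sum_iu_i\delta_{X_i}$. For a test function $\zeta$ let
\begin{align*}
\cE(\zeta)&:=\sum_i\big(D_i\cdot\nabla\zeta(X_i)-u_i\Delta\zeta(X_i)\big),\\
\cS(\zeta)&:=\sum_i\big(\zeta(X_i+D_i)-\zeta(X_i)-D_i\cdot\nabla\zeta(X_i)\big).
\end{align*}
Adding the two definitions gives $-\Delta\U=X-Y+\eta+\cE+\cS$. Both $\cE$ and $\cS$ vanish on constants. With $\theta^r:=\Phi^r*(\cE+\cS)$, we therefore have
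\begin{equation}\label{equation}
-\Delta(\U_r-h^r-\theta^r)=\eta_r-\eps .
\end{equation}

We also need a local version of the cost. For $H>0$, a positive definite matrix $M$ and a parallelepiped $Q$, let $N_M(Q)$ be the least cost of a partial matching between $X\cap Q$ and $Y\cap Q$. Here a pair $(x,y)$ costs $\frac12(x-y)\cdot M(x-y)$, and each unmatched point of $X\cap Q$ costs $H$. Adding or removing a point changes $N_M(Q)$ by at most $H$.

\begin{proposition}\label{prop:linear}
Let $\Lambda^2\le H\le dL^2$ satisfy $\P(\max_iu_i>H)\le L^{-10d}$, and put
\[
\lambda:=\big(H\Lambda^{d/2}\big)^{\frac2{d+4}}\in[\Lambda,\sqrt H].
\]
Then w.o.p., the inequality $\max_iu_i\le H$ implies $\Lip v\les\lambda$ and, for dyadic $r$,
\begin{align}
\sup\big|v-\W_\T[\xi_r-\eps]\big|&\les\lambda^2\log(2H/\lambda^2)&&\text{if }\lambda\le r<2\lambda,\label{linear}\\
\sup|\theta^r|&\les H(\lambda/r)^{1/4}&&\text{if }r\ge\lambda\text{ and }d\ge3.\label{theta}
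\end{align}
Moreover, for every cube $Q$ of side $s$ with $\lambda\le s\ll L$,
\begin{equation}\label{local}
\big|s^{-d}\,\E N_I(Q)-n^{-1}\E\,\C(X,Y)\big|\les H\lambda/s .
\end{equation}
\end{proposition}

\begin{proof}
In Steps 2 and 3 we work on the event where $\max u_i\le H$ and where the estimates of Lemma \ref{lem:noise} and Step 1 hold.

\medskip
{\it Step 1} [The sampling error] We claim that w.o.p., if $\max u_i\le H$, then
\begin{equation}\label{sampling}
\sup|\Phi^r*\cE|\les\lambda^2(\lambda/r)^{\frac d2-1}\qquad\text{for dyadic }r\ge\lambda .
\end{equation}
Fix $x$, a dyadic $R\ge\lambda$ and a coordinate vector $e$. Define $a_i$ as in Proposition \ref{prop:jacobian}, with $f=\partial_e\zeta^R(\cdot-x)$ and with $2H$ in place of $H$. Since $|D_i|^2\le2u_i$, we have the deterministic bound
\[
|a_i|\le\bar a:=C(H+R\sqrt H)R^{-d}.
\]
For $|z|\bar a\le\frac12$, apply Proposition \ref{prop:jacobian} to $zf$ and use $\log(1+za_i)\ge za_i-z^2a_i^2$. This gives
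\[
\E\exp\Big(z\sum_ia_i-z^2\sum_ia_i^2\Big)\le1.
\]
W.o.p.\ at most $CR^d$ of the $a_i$ are nonzero. Take $z=\pm\frac1{2\bar a}R^{-d/2}\sqrt{\log L}$, which is allowed since $R^d\ge\log L$. By Markov's inequality, $|\sum a_i|\les\bar aR^{d/2}\sqrt{\log L}$ w.o.p. If $\max u_i\le H$, the truncation is inactive, and summing over $e$ we obtain
\[
|\zeta^R*\cE|\les(H+R\sqrt H)R^{-\frac d2}\sqrt{\log L}\les\lambda^2(\lambda/R)^{\frac d2-1}\,\frac{\sqrt{\log L}}{\Lambda^{d/2}} .
\]
The last factor equals $1$ for $d\ge3$ and $1/\log L$ for $d=2$. Summing over $R\ge r$ proves \eqref{sampling}.

\medskip
{\it Step 2} [The obstacle problem] Let $r\ge\lambda$ be dyadic with $r\ges\Lip v$. We show that
\begin{equation}\label{compare}
\big|v-\W_\T[-\Delta(h^r+\theta^r)-\eps]\big|\les r^2 .
\end{equation}
By \eqref{dual} and \eqref{basic}, $|u_i-v(x)|\les r^2$ for $X_i\in B_r(x)$. With \eqref{counts} this gives
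\[
|\U_r-v|\les r^2+H(\Lambda/r)^{d/2}\les r^2.
\]
Since $v=0$ on $\eta$, we get $\U_r\les r^2$ on $\spt\eta_r$. Now \eqref{compare} follows from \eqref{equation} and Lemma \ref{lem:obstacle}(ii). For later use, we note that Taylor's formula gives
\begin{equation}\label{crude}
|\zeta^R*\cS|+R\,|\nabla(\zeta^R*\cS)|\les r^2\qquad\text{for dyadic }R\ge r .
\end{equation}

\medskip
{\it Step 3} [The Lipschitz bound] Suppose that the estimates at hand do not imply $\Lip v\les\lambda$ for small $\eps$. Then there is a sequence of configurations satisfying them, with $\eps\to0$ and $\Lip v/\lambda\to\infty$. As $\Lip v\les L$, we can choose a dyadic $r\sim\Lip v$.

The operator $\W_\T$ commutes with translations. Hence \eqref{compare} and Lemma \ref{lem:obstacle}(i) bound the increments of $v$ by those of $h^r+\theta^r$, up to an error $Cr^2$. By \eqref{counts}, \eqref{sampling} and \eqref{crude},
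\[
|v(x+y)-v(x)|\les r^2+\Lambda|y|+r^2\sum_{R\ge r}\min\{1,|y|/R\}\les r^2\log(2+|y|/r)+\lambda|y| .
\]
Blow up at scale $r$ at a point where $|\nabla v|\ge\frac12\Lip v$. Using \eqref{counts} at an intermediate scale, we see that $\alpha=\beta=1$. By \eqref{blowup} and Lemma \ref{lem:liouville}, $V$ is affine. It grows at most logarithmically, so it is constant. But gradients of convex functions converge wherever the limit is differentiable, so $|\nabla V(0)|\ges1$. This is a contradiction.

\medskip
{\it Step 4} [Isotropy of the displacements] Let $S(Q):=\sum_{X_i\in Q}D_i\otimes D_i$. We claim that there is a deterministic number $0\le a\les\lambda^2$ such that w.o.p., if $\max u_i\le H$, all dyadic cubes $Q$ of side $\lambda\le s\ll L$ satisfy
\begin{equation}\label{isotropy}
\big|s^{-d}S(Q)-\tfrac{2a}dI\big|\les H(\lambda/s)^{1/2}.
\end{equation}
Let $\cG$ be the event that $\max u_i\le H$, that $\Lip v\le C\lambda$, and that every ball of radius $\lambda$ contains at most $C\lambda^d$ points. It is translation invariant, and $\P(\cG^c)\les L^{-10d}$ by Step 3. Set $a:=n^{-1}\E[\C\1_\cG]$.

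Let $Q$ be the image of a cube of side $s$ under a linear map of bounded distortion. On $\cG$, only $O(\lambda s^{d-1})$ matched pairs cross $\partial Q$. Restricting $\pi$ to $Q$ gives the first of the following inequalities, and \eqref{dual} together with $u_i\le H$ gives the second:
\begin{align}
N_M(Q)&\le\tfrac12M:S(Q)+CH\lambda s^{d-1},\label{Nup}\\
N_I(Q)&\ge\sum_{X_i\in Q}u_i-\sum_{Y_j\in Q}v(Y_j)\ge\tfrac12\tr S(Q)-CH\lambda s^{d-1}.\label{Nlow}
\end{align}
By translation invariance, $\E[\frac12\tr S(Q)\1_\cG]=a|Q|$. Therefore
\[
\E N_I(Q)=a|Q|+O(H\lambda s^{d-1}),
\]
which contains \eqref{local}.

Now let $Q$ be a cube and $M=e^{\pm zE}$, where $z=(\lambda/s)^{1/2}$ and $E$ runs through an orthonormal basis of the trace-free symmetric matrices. Since $\det M=1$, the variable $N_M(Q)$ has the law of $N_I(M^{1/2}Q)$. It deviates from its mean by $\les Hs^{d/2}\sqrt{\log L}\les H\lambda s^{d-1}$ w.o.p. To see this, condition on the numbers of points in $Q$, apply the bounded differences inequality, and note that the conditional mean is $H$-Lipschitz in these numbers. The same holds for $M=I$. So \eqref{Nup} and \eqref{Nlow} give
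\[
\tr S(Q)=2as^d+O(H\lambda s^{d-1}),\qquad(M-I):S(Q)\ge-CH\lambda s^{d-1}.
\]
Expanding the exponential with both signs and using $\tr S(Q)\les\lambda^2s^d$, we find
\[
s^{-d}|E:S(Q)|\les\frac{H\lambda}{sz}+z\lambda^2\les Hz.
\]
This proves \eqref{isotropy}.

\medskip
{\it Step 5} [Conclusion] For dyadic $R\ge\lambda$, divide $\T$ into dyadic cubes $Q$ of side $s\sim\sqrt{\lambda R}$, $s\ge\lambda$, with centers $x_Q$. By Taylor's formula,
\[
(\zeta^R*\cS)(x)=\tfrac12\sum_Q\nabla^2\zeta^R(x-x_Q):S(Q)+O(\lambda^2s/R).
\]
Since $\int\nabla^2\zeta^R=0$, the constant matrix in \eqref{isotropy} contributes $O(\lambda^2s/R)$. Together with \eqref{crude}, this shows that
\[
|\zeta^R*\cS|\les\min\{\lambda^2,H(\lambda/R)^{1/4}\}.
\]
We sum over $R\ge r$ and add \eqref{sampling}. This gives \eqref{theta}, as well as $|\theta^r|\les\lambda^2\log(2H/\lambda^2)$. The latter, with \eqref{compare} and Lemma \ref{lem:obstacle}(i), gives \eqref{linear}.
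\end{proof}

The error in \eqref{linear} is sublinear in $H$, which allows us to remove the assumption on $H$.

\begin{corollary}\label{cor:bound}
W.o.p., $\max_iu_i\les H_*$.
\end{corollary}

\begin{proof}
Let $H$ be as in Proposition \ref{prop:linear}. By \eqref{linear} and Lemma \ref{lem:noise}, w.o.p.\ the bound $\max u_i\le H$ implies
\[
\max u_i\le\sup v+C\lambda^2\les H_*+\lambda^2\log(2H/\lambda^2).
\]
Since $\lambda^2/H=(\Lambda^2/H)^{d/(d+4)}$, this gives $\max u_i\le H/2$ as long as $H\ge CH_*$. We start from $H=dL^2$ and halve $O(\log L)$ times.
\end{proof}

We turn to Theorem \ref{th:price}. In the three proofs below,
\[
t:=\log\tfrac1\eps\sim\log L,\qquad\ell:=\eps^{-2/d},
\]
and Proposition \ref{prop:linear} is applied with $H\sim H_*$.

\begin{proof}[Proof of Theorem \ref{th:price}(i)]
Let $r$ be as in \eqref{linear}. Up to powers of $t$, we have $H=\eps\ell^2=\ell^{2-d/2}$, with $r=\ell^{1/3}$ for $d=2$ and $r=\ell^{1/7}$ for $d=3$. Put $m=\eps^{-\gamma}$ and $R=m\ell$, with $\gamma>0$ small. The error in \eqref{linear} is then at most $\eps\ell^2/m$. Since $H_*\ll\eps R^2/m$, Lemmas \ref{lem:noise} and \ref{lem:obstacle} give, w.o.p.,
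\[
\W_{B_R}[\xi_r-\eps]\le\W_\T[\xi_r-\eps]\le\W_{B_R}\big[\xi_r-\eps+\tfrac\eps m\big]+\frac{\eps|x|^2}{2dm}\quad\text{in }B_R .
\]
Apply Lemma \ref{lem:coupling} with $s=r$ and a cube $Q\supset B_{2R}$ of side $\sim R$. The function
\[
g:=G_r*(\1_Q\xi)-\sqrt2\,G*(\1_Q\Xi)
\]
satisfies $-\Delta g=\xi_r-\sqrt2\,\Xi$ in $B_R$. W.o.p., the Gaussian field $(G-G_r)*(\1_Q\Xi)$ is $\les t\,r^{2-d/2}$ there. Hence, outside an event of probability $\les\eps^{13d}$,
\[
\sup_{B_R}|g|\les t^C\big(r^{2-\frac d2}+r^{-\frac d2}R^{2-\frac d2}\big)\le\eps\ell^2/m .
\]
By Lemma \ref{lem:obstacle}(i) we may replace $\xi_r$ by $\sqrt2\,\Xi$ in the outer terms above. We rescale space by $\ell$, and keep the name $\Xi$ for the rescaled white noise. For $|x|\le m/2$ we obtain
\[
W_{1,m}(x)-\frac Cm\le\frac{v(\ell x)}{\eps\ell^2}\le W_{1-1/m,\infty}(x)+\frac{C(1+|x|^2)}m .
\]
The variable $W(x)$ lies between the same bounds, and by Lemma \ref{lem:W} their expectations differ by $\les(1+|x|^2)/m$. On the exceptional event, use Corollary \ref{cor:bound} for $v$. For $W$, write $W=(W-W_{1,m})+W_{1,m}$ and recall that $\E W_{1,m}^2\les m^C$.
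\end{proof}

\begin{proof}[Proof of Theorem \ref{th:price}(ii)]
Now $H\sim t$ and $\lambda^2\sim t^{3/4}$. By \eqref{linear} it suffices to estimate the mean of $\W:=\W_\T[\xi_r-\eps]$ for $r\sim\lambda$. Let $R\sim\ell t$ be dyadic and $g:=h^r-h^R=(G_r-G_R)*\xi$. By Lemma \ref{lem:noise}, w.o.p.,
\[
-\Delta g=\xi_r-\xi_R,\qquad|\xi_R|\le\eps/2,\qquad|g|+|\nabla g|\les t .
\]

{\it Step 1} [Upper bound] Let $Z>0$ solve $(2\pi\eps-\Delta)Z=e^{-4\pi g}$ on $\T$. Then $\Delta\log Z\le\Delta Z/Z\le2\pi\eps$. The kernel of $(2\pi\eps-\Delta)^{-1}$ is $\ges|x|^{-2}$ on $B_1$. Integrating it over $B_{1/t}$ shows that $Z\ges t^{-2}e^{-4\pi g}$. Hence $g+\frac1{4\pi}\log Z+C\log t$ is admissible. Since $\E g(0)=0$, Jensen's inequality gives
\[
\E\W(0)\le\frac1{4\pi}\log\frac{\E e^{-4\pi g(0)}}{2\pi\eps}+o(t).
\]
The kernel $G_r-G_R$ tends to zero uniformly, and
\[
\|G_r-G_R\|_2^2=\frac1{8\pi^2}\log\frac Rr+O(1)=\frac{t+o(t)}{16\pi^2}.
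\]
For every $f$ we have $\log\E\exp\int f\,d(X-1)\le\int(e^f-1-f)$, and the analogous bound holds for $Y$. Thus $\log\E e^{-4\pi g(0)}\le t+o(t)$, and $\E\W(0)\le\frac t{2\pi}+o(t)$.

\medskip
{\it Step 2} [Lower bound] Let $\mathsf B$ be an independent Brownian motion with generator $\Delta$, started at $0$. Every admissible $w$ satisfies $\Delta(w-g)\le2\eps$. By optional stopping and $w\ge0$,
\begin{equation}\label{stopping}
\W(0)\ge g(0)+\E_{\mathsf B}[-g(\mathsf B_T)]-2
\end{equation}
for every stopping time $T\le\eps^{-1}=\ell^2$.

By \eqref{bernstein}, $g$ differs from $(G_{t^2}-G_\ell)*\xi$ by $\les\sqrt{t\log t}$. By Lemma \ref{lem:coupling} with $s=t$, the latter differs from $\sqrt2\,(G_{t^2}-G_\ell)*\Xi$ by $O(1)$ on $B_{\ell t}$, with probability tending to one. This Gaussian field has the law of $\frac1{2\pi}\Gamma^a(\cdot/\ell)$ with $\log\frac1a=\frac t2+o(t)$. Moreover, with probability tending to one, $\mathsf B$ stays in $B_{\ell t}$ until time $\ell^2$.

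Fix $q<2$. By Lemma \ref{lem:thick}, the path reaches $\{-g\ge\frac{qt}{4\pi}\}$ before time $\ell^2$ with probability tending to one. In \eqref{stopping}, let $T$ be the minimum of this hitting time and $\ell^2$. Since $|g|\les t$, we get $\E\W(0)\ge\frac{qt}{4\pi}-o(t)$. Now let $q\to2$.
\end{proof}

For $d\ge5$ the error in \eqref{linear} is as large as $v$ itself, and we have to return to the nonlinear equation.

\begin{proof}[Proof of Theorem \ref{th:price}(iii)]
Put $\sigma:=t^{1/d}$, so that $\Lambda\sim\lambda\sim\sigma$ and $H\sim\sigma^2$. We use blow-ups at scale $\sigma$ along realizations with $\max u_i\le H$. By a diagonal argument, these realizations can be chosen to satisfy countably many further conditions whose probabilities tend to one. The limit $V$ is bounded and nonnegative. By \eqref{basic}, the rescaled measures $\sigma^{-2}\U$ converge to $U\alpha$, with $U$ as in \eqref{defU}.

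\medskip
{\it Step 1} [Typical points] If we blow up at the origin, the law of large numbers gives $\alpha=\beta=1$. By Lemma \ref{lem:liouville}, $V$ is constant, and so $U=V$. Consequently, for $r\sim\sigma$, the difference $\sigma^{-2}(v(0)-\U_r(0))$ tends to zero in probability. It is bounded w.o.p., so
\begin{equation}\label{typical}
\E v(0)=\E\,\U_r(0)+o(\sigma^2).
\end{equation}

{\it Step 2} [Lower bound] Let $0<\kappa<\kappa_d$. We claim that $\P(v(0)\le\kappa\sigma^2)\to0$.

By truncation and Fatou's lemma, there are $K$ and radial densities $\alpha\le1\le\bar\beta$, bounded away from $0$ and $\infty$ and equal to one outside a ball, such that
\[
\Ent(\alpha,\bar\beta)<1,\qquad\int_0^K(\tau(r)-r)\,dr>\kappa,\qquad\text{where }\tau:=\tau_{\alpha,\bar\beta}.
\]
Choose $\delta>0$ so small that the integral exceeds $\kappa+\delta$ and that $\beta:=\bar\beta+\delta\1_{B_K}$ satisfies $\Ent(\alpha,\beta)<1-\delta$.

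Let $X'$ and $Y'$ be independent Poisson processes on $\T$ with intensities $(1-\eps)\alpha(\cdot/\sigma)$ and $(1+2\eps)\beta(\cdot/\sigma)$. Since $\eps\sqrt n\to\infty$, we can arrange that $X'\subset X$ and $Y'\supset Y$ with probability tending to one. Their price then satisfies $v'\le v$, by Shapley's theorem.

For the constant intensities $1-\eps$ and $1+2\eps$, translation invariance shows that $B_t$ contains an unmatched point with probability $\les\eps t^d$. The law of $(X',Y')$ has a density with respect to this homogeneous law. By the law of large numbers, its logarithm, evaluated at $(X',Y')$, is $t\Ent(\alpha,\beta)+o(t)$ in probability. So the probability that $Y'$ has an unmatched point in $B_t$ is at most
\[
o(1)+C\eps^{\delta-1}\eps\,t^d=o(1).
\]

Suppose the claim fails, and blow up both configurations at the origin. By Step 1, $V$ is a constant not exceeding $\kappa$. Hence $0\le V'\le\kappa$, and $\psi':=V'+\frac12|\cdot|^2$ satisfies $\nabla\psi'\sharp\beta=\alpha$. The gradient of the convex function $\bar\psi(y):=\int_0^{|y|}\tau$ is a homeomorphism that sends $\bar\beta$ to $\alpha$. The open set
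\[
\Omega:=\{y\in B_K:\psi'(y)+\delta>\bar\psi(y)\}
\]
contains $0$ and is compactly contained in $B_K$. On $\partial\Omega$ we have $\psi'+\delta=\bar\psi$, so lowering supporting planes shows that $\partial\psi'(\Omega)\subset\nabla\bar\psi(\Omega)$. Therefore
\[
\beta(\Omega)\le\alpha(\partial\psi'(\Omega))\le\alpha(\nabla\bar\psi(\Omega))=\bar\beta(\Omega),
\]
which contradicts the definition of $\beta$.

\medskip
{\it Step 3} [Upper bound] Fix a large $K$ and a dyadic $r\in[K\sigma,2K\sigma)$. By \eqref{potential} and \eqref{theta}, w.o.p.\ $|h^r|+|\theta^r|\les K^{-1/4}\sigma^2$. Testing \eqref{equation} with $\U_r-h^r-\theta^r$ gives
\[
\int_\T(\U_r-h^r-\theta^r)(\eta_r-\eps)\ge0.
\]
Together with \eqref{typical}, this yields
\begin{equation}\label{palm}
\E\,\frac1k\sum_{y\in\eta}(\U_r*\rho_r)(y)\ge\E v(0)-CK^{-1/4}\sigma^2-o(\sigma^2).
\end{equation}
The summands are $\les\sigma^2$ w.o.p.

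For $f,g\in C_c(\R^d)$ and measures $\alpha,\beta$, let
\[
J_{f,g}(\alpha,\beta):=\int f\,d\alpha+\int g\,d\beta-\int(e^f+e^g-2).
\]
The supremum of $J_{f,g}$ over a countable dense family of pairs $(f,g)$ equals $\Ent(\alpha,\beta)$, and is infinite unless both measures have densities. For the configuration rescaled around $Y_j$, the exponential moment bound used in the proof of (ii) gives $\E\exp(tJ_{f,g})\le C(f,g)$. So for each $\delta>0$, the expected number of $j$ with $J_{f,g}>1+\delta$ is $O(n\eps^{1+\delta})=o(k)$. These points may be removed from the sum in \eqref{palm}.

By a diagonal argument we find realizations and points $y_0\in\eta$ at which the summand is at least the right-hand side of \eqref{palm}, and whose blow-ups satisfy $\Ent(\alpha,\beta)\le1$. Since $v(y_0)=0$, the limit has $V(0)=0$, and Lemma \ref{lem:symm} applies. Along a subsequence $r/\sigma\to K'\in[K,2K]$. With the radial probability density $\chi=\rho_{K'}*\rho_{K'}$,
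\[
\sigma^{-2}(\U_r*\rho_r)(y_0)\to\int U\alpha\chi\le\kappa_d+CK^{-d}\int_{B_{4K}}|\alpha-1|\le\kappa_d+CK^{-d/2}.
\]
Thus $\limsup\sigma^{-2}\E v(0)\le\kappa_d+CK^{-1/4}$, and we let $K\to\infty$.
\end{proof}

It remains to pass from the price to the cost.

\begin{proof}[Proof of Theorem \ref{th:cost}]
Here $\eps$ is a small real number and $k=\lceil\eps n\rceil$.

\medskip
{\it Step 1} [Existence of the limit] Let $L\ge\eps^{-5}$, and consider a torus of side $L'\in[L,L^2]$ and volume $n'$. By Corollary \ref{cor:bound}, we may apply \eqref{local} on it with $H=L^{1/4}$ and $s=L^{1/2}$. Since $\lambda\le\sqrt H$,
\[
c_{n'}(\eps)=s^{-d}\,\E N_I(Q)+O(L^{-1/8}).
\]
The points in $Q$ can be coupled with Poisson processes of intensities $1$ and $1+\eps$ so that the expected number of discrepancies is $\les1+s^{2d}/n'\les1$. Up to $O(H)$, the expectation $\E N_I(Q)$ is therefore independent of $n'$, and $|c_{n'}(\eps)-c_n(\eps)|\les L^{-1/8}$. Iterating along $L,L^2,L^4,\dots$, we conclude that $c(\eps)$ exists and that
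\begin{equation}\label{rate}
|c_n(\eps)-c(\eps)|\les L^{-1/8}\qquad\text{for }L\ge\eps^{-5}.
\end{equation}
This also proves the last assertion of the theorem.

\medskip
{\it Step 2} [Summing the prices] Let $\eps/2\le\eps'\le\eps$ and $L\sim\eps^{-16}$. Write $v_k$ for the price when $|Y|=n+k$. By \eqref{price} and \eqref{rate},
\[
c(\eps')-c(\eps)=\frac1n\sum_{\lceil\eps'n\rceil\le k<\lceil\eps n\rceil}\E v_k(0)+O(\eps^2).
\]
Theorem \ref{th:price} applies to every term. We sum over dyadic values of $\eps$. For $d=2$ we obtain
\[
c(\eps)=A_2\log\tfrac1\eps+b+O(\eps^\gamma).
\]
For $d\ge3$ we obtain that $c(0^+):=\lim_{\eps\to0}c(\eps)$ is finite, and that the stated expansions hold with $c(0^+)$ in place of $c(0)$.

\medskip
{\it Step 3} [The balanced limit] Let $d\ge3$ and $\eps=L^{-1/16}$. We use $v_0\les L^2$, and Corollary \ref{cor:bound} for $k\ge1$:
\[
0\le c_n(0)-c_n(\eps)\les\frac{L^2}n+\frac{\log L}n\sum_{1\le k\le\eps n}\Big(\frac kn\Big)^{-1/3}\les\frac1L+\eps^{2/3}\log L .
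\]
With \eqref{rate}, this shows that $c_n(0)\to c(0^+)$.

\medskip
{\it Step 4} [The planar constant] Let $d=2$, $L\sim\eps^{-16}$ and $t=\log\frac1\eps$. We show that $A_2=\frac1{2\pi}$.

Divide $\T$ into squares of side $s\sim t/\eps$. W.o.p.\ each of them contains $N\sim s^2$ points of $X$ and at least as many points of $Y$. We discard the surplus and match within each square. By \cite{AST}, the expected optimal cost $\sum\frac12|x-y|^2$ between two samples of $N$ uniform points in the unit square is $(\frac1{4\pi}+o(1))\log N$. Hence $c_n(\eps)\le(\frac1{2\pi}+o(1))\,t$, and $A_2\le\frac1{2\pi}$.

For the converse we test with the solution of a Poisson equation, as in \cite{AST}. Fix a small $\delta>0$, and let $r=\eps^{-\delta}$, $R=\eps^{\delta-1}$ and $g=(G_r-G_R)*\xi$. By \eqref{bernstein}, w.o.p.
\[
|g|\les tR,\qquad|\nabla g|\les t,\qquad|\nabla^2g|\les t/r.
\]
In particular, $|\int g\,d\eta|\les ktR=o(n)$. Replacing $X$ by $X_{\sqrt r}$, we also get $\sum_i|\nabla g(X_i)|^2=\int|\nabla g|^2+o(n)$. Since $\int g=0$, Taylor's formula and Young's inequality give
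\[
\int g\,d\xi+\int g\,d\eta=\sum_i\big(g(X_i)-g(Y_{\pi(i)})\big)\le\frac12\int|\nabla g|^2+(1+o(1))\,\C(X,Y)+o(n).
\]
Both $(G_r-G_R)(0)$ and $\|\nabla(G_r-G_R)\|_2^2$ equal $\frac1{2\pi}\log\frac Rr+O(1)$. So $\int g\,d\xi$ and $\int|\nabla g|^2$ both have expectation $\frac n\pi\log\frac Rr+O(n)$. It follows that $c_n(\eps)\ge(\frac{1-2\delta}{2\pi}-o(1))\,t$, and we let $\delta\to0$.
\end{proof}

\end{document}
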